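\documentclass[11pt,letterpaper]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{On the flatness of polynomials with unimodular coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Erd\H{o}s and Littlewood asked how close to constant the modulus of a polynomial with $n$ unimodular coefficients can be on the unit circle. Kahane showed that it can be $\sqrt n+o(\sqrt n)$, and Bombieri and Bourgain reduced the error to $O(n^{7/18+\epsilon})$. We prove that no positive power of $n$ is needed: for every $\epsilon>0$ and all large $n$, there is such a polynomial $f_n$ with
\[
\sqrt n-n^\epsilon\le\abs{f_n(z)}\le\sqrt n+n^\epsilon\quad\text{for $\abs z=1$}.
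\]
The coefficients can be taken to be $q$-th roots of unity for any $q\ge\sqrt n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\norm f_r$ be the $L^r$ norm of a polynomial $f$ with respect to normalised arc length on the unit circle. If $f$ has degree $n-1$ and unimodular coefficients, then $\norm f_2=\sqrt n$, and the flatness of $f$ is measured by
\[
D(f)=\max_{\abs z=1}\,\big\lvert\abs{f(z)}-\sqrt n\,\big\rvert.
\]
Erd\H{o}s~\cite{Erdos} expected that $\norm f_\infty\ge(1+c)\sqrt n$ for some constant $c>0$, while Littlewood~\cite{Littlewood} asked whether $D(f)=o(\sqrt n)$ is possible. Kahane~\cite{Kahane}, refining a probabilistic method due to K\"orner~\cite{Korner}, constructed polynomials with $D(f)=O(n^{15/34}\sqrt{\log n})$. Bombieri and Bourgain~\cite{BB} obtained
\[
D(f)=O(n^{7/18+\epsilon}),
\]
which appears to be the best published bound (see~\cite{Erdelyi} for a recent account). For coefficients $-1$ and $1$, polynomials whose modulus has order $\sqrt n$ on the whole circle were found in~\cite{BBMST}, and $D(f)=o(\sqrt n)$ is the subject of the recent preprint~\cite{OpenAI}.

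We shall prove that the exponent $7/18$ can be replaced by $0$.

\begin{theorem}
\label{thm:flat}
For every $\epsilon>0$ and all sufficiently large $n$, there is a polynomial $f_n$ of degree $n-1$ with unimodular coefficients such that $D(f_n)\le n^\epsilon$.
\end{theorem}

Littlewood also posed the mean square version of the problem, which asks for the least possible growth of $\norm{f_n}_4^4-\norm{f_n}_2^4$. Schmidt~\cite{Schmidt} showed that this difference is asymptotic to $(2/\pi)n^{3/2}$ for Chu sequences and to $(4/\pi^2)n^{3/2}$ for Frank sequences of length $n$, and asked whether the second constant can be lowered (see~\cite{Du} for recent related work). For the Mahler measure $M(f_n)$, the geometric mean of $\abs{f_n}$ on the circle, Beller and Newman~\cite{BN} achieved $\sqrt n-O(\log n)$. Theorem~\ref{thm:flat} improves both error terms by a factor $n^{1/2-\epsilon}$, and it does so over the alphabet used by Frank sequences.

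\begin{theorem}
\label{thm:roots}
For every $\epsilon>0$, all sufficiently large $n$, and every integer $q\ge\sqrt n$, there is a polynomial $f_n$ of degree $n-1$, whose coefficients are $q$-th roots of unity, such that
\[
D(f_n)\le n^\epsilon,\qquad \norm{f_n}_4^4-\norm{f_n}_2^4\le n^{1+\epsilon},\qquad M(f_n)\ge\sqrt n-n^{-1/2+\epsilon}.
\]
\end{theorem}

As in~\cite{Kahane} and~\cite{BB}, we start from a flat function built from quadratic phases and then correct its coefficients. Our correction has size about $n^{1/4}$ on the circle. We arrange that it is perpendicular to the main term at every point, so that it changes the modulus only to second order. To this end we add to each part of the correction a mirror image of itself. The image disturbs the moduli of other coefficients, which is repaired by a second image, and so on. The main term is assembled from many short quadratic phases in such a way that the seventh image is exactly the correction required at another place, and then the process stops.

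The relation between small phase perturbations and mirror images is known in radar as the theory of paired echoes~\cite{Klauder}, and the operators involved come from the metaplectic representation~\cite{Folland}. The new ingredients are the closed chain of reflections (Lemma~\ref{lem:seven}), an arrangement of the main term in which all required chains exist (Lemma~\ref{lem:layout}), and a compatible way of ending each quadratic phase (Lemma~\ref{lem:end}).

It remains open whether $D(f_n)$ can be bounded. We know no lower bound better than the trivial one of order $n^{-1/2}$, so we do not claim that Theorem~\ref{thm:flat} is best possible.

\section{Proof of Theorem~\ref{thm:flat}}

We first fix notation and recall some standard estimates. Let $0<\delta<1/100$, let $n$ be large in terms of $\delta$, and put
\[
\lambda=n^\delta,\qquad N=16\lceil\lambda\rceil,\qquad Y=\lambda^{-6}\sqrt n,\qquad L=\bigg\lceil\frac{\log n}{\sqrt{\log\log n}}\bigg\rceil.
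\]
Implied constants may depend on $\delta$, on exponents, and on orders of derivatives. We write $X\lesssim Z$ if $\abs X\ll\lambda^CZ$ for an \emph{absolute} constant $C$. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. For a function of $x$ on an unbounded set we require $O(n^{-A}(1+\abs x)^{-2})$. For each constant $C>1$, we have $C^L=n^{o(1)}$, and $C^L/L!$ is negligible. Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.

Write $e(x)=e^{2\pi ix}$ and
\[
\hat u(\xi)=\int_\R u(x)e(-x\xi)\,dx,\qquad F_u(\xi)=\sum_{k\in\Z}u(k)e(-k\xi).
\]
For a Schwartz function $u$, Poisson summation gives $F_u(\xi)=\sum_{l\in\Z}\hat u(\xi+l)$. We shall find a sequence $a'$, unimodular on $\{0,\dots,n\}$ and zero elsewhere, such that
\begin{equation}
\abs{F_{a'}(\xi)}-\sqrt n\lesssim1\quad\text{for all $\xi$}. \label{eqn:goal}
\end{equation}
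The theorem follows by deleting the last term and taking $\delta$ small.

Let $\Theta$ be a smooth real function on an interval containing the support of $g$, and let $\Var(g)$ be the sum of $\sup\abs g$ and the total variation of $g$. The following facts are nonstationary phase, stationary phase, and van der Corput's estimates (see~\cite[Ch.~VIII]{Stein} and~\cite[Theorem~2.2]{GK}).
\begin{enumerate}
\item[(A)] Suppose that $g^{(k)}\ll H^{-k}$ and $\Theta^{(k+1)}\ll\abs{\Theta'}H^{-k}$ for $k\ge0$, and that $\abs{\Theta'}\ge G$. Then $\int g\,e(\Theta)$ is $O((HG)^{-A})$ times the length of the interval.
\item[(B)] Suppose that the interval has length $O(H)$, that $-\Theta''\asymp G$, and that $g^{(k)}\ll H^{-k}$ and $\Theta^{(k+2)}\ll GH^{-k}$ for $k\ge0$. If $\Theta'(y)=0$ and $g(y)=1$, then
\[
\int g\,e(\Theta)=\abs{\Theta''(y)}^{-1/2}e\big(\Theta(y)-\tfrac18\big)+O(H^{-2}G^{-3/2}).
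\]
\item[(C)] The integral $\int g\,e(\Theta)$ is $O(\Var(g)/G)$ if $\Theta'$ is monotone and $\abs{\Theta'}\ge G$, and is $O(\Var(g)/\sqrt G)$ if $\abs{\Theta''}\ge G$. If $\abs{\Theta''}\asymp1/n$ and the interval has length at most $n$, then $\sum_kg(k)e(\Theta(k))\ll\Var(g)\sqrt n$.
\end{enumerate}

We now introduce the reflections. The coordinates of a point $(t,\xi)\in\R^2$ are called its \emph{time} and \emph{frequency}, where time $t$ corresponds to $x=nt$. A \emph{chirp} of \emph{rate} $\kappa\ne0$ is a function
\[
c(x)=\zeta\,e\Big(\frac{\kappa x^2}{2n}+\omega x\Big)\quad\text{with $\abs\zeta=1$ and $\omega\in\R$},
\]
and its \emph{line} is given by $\xi=\kappa t+\omega$. As a distribution, it has Fourier transform $\hat c(\xi)=\zeta'\sqrt{n/\abs\kappa}\,e(-n(\xi-\omega)^2/(2\kappa))$ with $\abs{\zeta'}=1$. Define antiunitary operators by
\[
S_cu=-c^2\,\overline u,\qquad\widehat{R_cu}=-(\hat c/\abs{\hat c})^2\,\overline{\hat u},\qquad Tu(x)=e(x/8)\,\overline{u(n-x)}.
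\]
The purpose of the first two is that, pointwise,
\begin{equation}
u+S_cu=2ic\,\im(\overline cu)\qquad\text{and}\qquad\hat u+\widehat{R_cu}\in i\hat c\,\R. \label{eqn:perp}
\end{equation}
We use the same letters for the affine maps
\begin{gather*}
S_c(t,\xi)=(t,\,2(\kappa t+\omega)-\xi),\qquad R_c(t,\xi)=(2(\xi-\omega)/\kappa-t,\,\xi),\\
T(t,\xi)=(1-t,\,\xi+\tfrac18).
\end{gather*}
Thus $S_c$ and $R_c$ are the vertical and horizontal reflections in the line of~$c$. Let $\mathbf t$ be multiplication by $x/n$ and let $\mathbf f=(2\pi i)^{-1}d/dx$. Direct differentiation shows that each of these operators $W$, and hence each product of them, satisfies
\begin{equation}
(W^{-1}\mathbf tW,\;W^{-1}\mathbf fW)=W(\mathbf t,\mathbf f), \label{eqn:intertwine}
\end{equation}
where the affine map is meant on the right.

Call a Schwartz function $u$ \emph{localised at} $(t,\xi)$ if, for each $k\ge0$, applying any product of $k$ factors $\mathbf t-t$ or $\mathbf f-\xi$ to $u$ gives a function of $L^2(\R)$ norm $O(n\lambda^{-3k})$. In this case the inequality $\sup\abs g^2\le2\norm g_{L^2}\norm{g'}_{L^2}$ gives
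\[
u(x)\ll n^2(\lambda^3\abs{x/n-t})^{-k},\qquad\hat u(y)\ll n^2(\lambda^3\abs{y-\xi})^{-k}.
\]
Hence $u(x)$ is negligible for $\abs{x/n-t}\ge\lambda^{-2}/2$, and $\hat u(y)$ is negligible for $\abs{y-\xi}\ge\lambda^{-2}/2$. By~\eqref{eqn:intertwine}, if $u$ is localised at $w$, then $Wu$ is localised at~$Ww$ (only finitely many rates will occur).

\begin{lemma}
\label{lem:seven}
Let $c_1,\dots,c_7$ be chirps with rates
\begin{equation}
(\kappa_1,\dots,\kappa_7)=(-1,\,1,\,1,\,\tfrac12,\,1,\,-\tfrac12,\,1). \label{eqn:rates}
\end{equation}
Let $M_0$ be the identity, and put $M_i=R_{c_i}M_{i-1}$ for odd $i$ and $M_i=S_{c_i}M_{i-1}$ for even $i$.
\begin{enumerate}
\item[(i)] If $M_7w=Tw$ for some point $w$, then $M_7=T$ as operators, after multiplying $c_7$ by a suitable unimodular constant.
\item[(ii)] Let $u$ be smooth with compact support, and let $u^*$ be $u$ for even $i$ and $\overline u$ for odd $i$. For $1\le i\le6$, we have $M_iu(x)=\int K_i(x,y)u^*(y)\,dy$, where each $K_i(\cdot,y)$ is a constant of size $O(n^{-1/2})$ times a chirp of rate $\rho_i$, and
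\[
(\rho_1,\dots,\rho_6)=(-\tfrac12,\,\tfrac52,\,\tfrac58,\,\tfrac38,\,-\tfrac32,\,\tfrac12).
\]
For $0\le i\le7$, the function $\widehat{M_iu}$ is obtained from $u^*$ by integration against a kernel of size $O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The linear parts of $M_1,\dots,M_7$ send $(t,\xi)$ to
\begin{equation}
\begin{gathered}
(-t-2\xi,\;\xi),\quad(-t-2\xi,\;-2t-5\xi),\quad(-3t-8\xi,\;-2t-5\xi),\\
(-3t-8\xi,\;-t-3\xi),\quad(t+2\xi,\;-t-3\xi),\quad(t+2\xi,\;\xi),\quad(-t,\;\xi).
\end{gathered} \label{eqn:linear}
\end{equation}
In (i), the affine maps $M_7$ and $T$ therefore agree. By~\eqref{eqn:intertwine}, the unitary operator $T^{-1}M_7$ commutes with $x$ and $d/dx$ on Schwartz functions. It thus multiplies $e^{-x^2}$ by a constant, and multiplies every $x^ke^{-x^2}$ by the same constant, so it is a scalar. Multiplying $c_7$ by $\zeta$ multiplies $M_7$ by $\zeta^2$, which proves~(i).

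For (ii), the operators are continuous on tempered distributions, and $K_i(\cdot,y)$ is the image of the point mass at $y$. Its first image has a unimodular Fourier transform and is a multiple of a chirp of rate $\kappa_1/2$. After that, $S_{c_i}$ replaces a rate $\rho$ by $2\kappa_i-\rho$ and preserves the modulus, while $R_{c_i}$ replaces $1/\rho$ by $2/\kappa_i-1/\rho$ and preserves the modulus of the Fourier transform. The claims follow from the formula for $\hat c$.
\end{proof}

Next we decide where to put the chirps. The \emph{grid} is $N^{-1}\Z^2$. It divides the time interval $[0,1]$ and the frequency circle $\R/\Z$ into $N$ \emph{cells} each. A \emph{piece} is a triple $P=(c,I,\gamma)$ of the following kind. The chirp $c$ has rate $\pm1$ or $\pm\frac12$. The part of its line over the interval $I\subseteq[0,1]$, called the \emph{segment} of $P$, joins two consecutive grid points of that line, called the \emph{ends} of $P$. The frequencies on the segment then form a cell $\Xi$.
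\begin{itemize}
\item If the rate is $\pm1$, then $\gamma=1$. We call $P$ \emph{single} and say that it \emph{occupies} the time cell $I$ and the frequency cell $\Xi$.
\item If the rate is $\pm\frac12$, then $\gamma(x)=\sqrt2\cos(\pi x/2+\pi l/4)$ with $l$ odd. We call $P$ \emph{double} and say that it occupies the two time cells in $I$ and the two frequency cells $\Xi\pm\frac14$.
\end{itemize}
In both cases $\gamma(k)=\pm1$ for integral $k$. The triple $TP=(Tc,1-I,\gamma(n-\cdot))$ is again a piece. A \emph{layout} is a set of pieces that occupies each cell exactly once and is partitioned into pairs $(P,TP)$.

A \emph{route} from a point $w$ consists of pieces $P_1,\dots,P_7$ of the layout with the following properties. Their chirps have the rates~\eqref{eqn:rates} and satisfy $M_7=T$ as operators. Moreover, the midpoint of $M_{i-1}w$ and $M_iw$ lies on the segment of $P_i$, at distance at least $\lambda^{-2}$ from both ends in each coordinate.

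We identify pieces whose chirps differ by a factor $e(lx)$ with $l\in\Z$. This factor does not affect values at integers. It conjugates $R_c$ and $S_c$ and commutes with $T$, so the existence of a route from $w$ depends on the frequency of $w$ only modulo $1$.

\begin{lemma}
\label{lem:layout}
There is a layout such that, for every grid point $w$ with time in $[0,1]$, there is a real $\eta$ for which routes exist from all of the points
\begin{equation}
w+(0,\,j\eta+\nu)\quad\text{with $j\in\Z$, $0<\abs j\le L$, and $\nu\in\{0,\tfrac12\}$}. \label{eqn:starts}
\end{equation}
\end{lemma}

\begin{proof}
We first select a bounded number of chirps. Given $(t,\xi)\in[0,1]^2$ with coordinates in $2N^{-1}\Z$, consider the path with vertices
\[
(t,\xi),\ (t_1,\xi),\ (t_1,\xi_1),\ (t_2,\xi_1),\ (t_2,\xi_2),\ (t_3,\xi_2),\ (t_3,\xi+\tfrac18),\ (1-t,\xi+\tfrac18),
\]
where $t_1,t_2,t_3\in[\frac14,\frac34]$ and $\xi_1,\xi_2\in[0,1]$ also lie in $2N^{-1}\Z$. The midpoints of its edges are grid points with times in $[\frac18,\frac78]$. Take a chirp of rate $\kappa_i$ whose line passes through the $i$-th midpoint. By Lemma~\ref{lem:seven}, we can arrange that $M_7=T$. Do the same for $(t,\xi+\frac12)$, with five new parameters.

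There is an absolute constant $0<\alpha<10^{-3}$ for which the ten parameters can always be chosen as follows.
\begin{itemize}
\item The times of the $14$ midpoints, together with their reflections in $\frac12$, are $28$ numbers with mutual distances at least $100\alpha$.
\item The frequencies of the midpoints have mutual distances at least $100\alpha$ modulo $\frac18$, except that the four with $i\in\{1,7\}$ are congruent.
\end{itemize}
Indeed, each difference concerned is a nonconstant affine function of the parameters, so each condition excludes a proportion $O(\alpha)$ of the choices. Carry this out for $O(1)$ centres $(t,\xi)$ such that every point of $[0,1]^2$ is within $\alpha$ of a centre in both coordinates.

Cut the resulting $O(1)$ lines into pieces, using a fixed $\gamma$ for double pieces. Call those for which $I$ and $1-I$ do not overlap \emph{candidates}. A \emph{class} is a set of eight frequency cells that are congruent modulo $\frac18$. Two candidates are \emph{adjacent} if they occupy frequency cells in the same class, or time cells that are equal or reflections of each other. Each candidate is adjacent to $O(1)$ others.

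Each class can be split into pairs $(\Xi,\Xi+\frac18)$ in two ways, both invariant under translation by $\frac12$. Choose one of them at random for each class. The \emph{mate} of a candidate $P$ is that one of $TP$ and $T^{-1}P$ whose frequency cells are paired with those of $P$. Also mark each candidate with probability~$\frac12$, all choices being independent. Keep a marked candidate and its mate if they share no cell with any other marked candidate or its mate.

The unoccupied time cells now form pairs $(I,1-I)$, and the unoccupied frequency cells form equally many pairs $(\Xi,\Xi+\frac18)$. We fill them with pairs $(P,TP)$ of single pieces and obtain a layout.

Fix a grid point $w\in[0,1]^2$ and a centre within $\alpha$ of it. Let $\alpha/(2L)\le\eta\le\alpha/L$, and reflect the points~\eqref{eqn:starts} in the chirps belonging to this centre and to~$\nu$. This gives $28L$ midpoints. By~\eqref{eqn:linear}, each is within $19\alpha$, in both coordinates, of the corresponding midpoint for the centre. Its derivative with respect to $\eta$ is $jv_i$, where $v_1,\dots,v_7$ are
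\[
(-1,1),\ (-2,-2),\ (-5,-5),\ (-8,-4),\ (-3,-3),\ (2,-1),\ (1,1).
\]
Discard those $\eta$ for which a midpoint is within $\lambda^{-2}$, in some coordinate, of an end of the candidate containing it. They form a proportion $O(LN\lambda^{-2})=o(1)$ of the interval. Each remaining $\eta$ determines $28L$ \emph{required} candidates, and the desired routes exist if all of these are kept.

By the two separation conditions and since $N\eta\to\infty$, no two required candidates are adjacent, with one exception. For each $j$, the four with $i\in\{1,7\}$ occupy cells $\Xi+l/8$ with $l=0,1,4,5$. For one splitting of this class, their mates occupy the cells with $l=7,2,3,6$. Let $\mathcal E_\eta$ be the event that these $2L$ classes are split in this way, that the required candidates are marked, and that all other candidates adjacent to them are unmarked. Then $\mathcal E_\eta$ has probability at least $2^{-O(L)}=n^{-o(1)}$, and it implies that the required candidates are kept.

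A given candidate is required only for a set of $\eta$ of measure $O(L/N)$. Hence, given $\eta$, the events $\mathcal E_\eta$ and $\mathcal E_{\eta'}$ depend on disjoint sets of random choices unless $\eta'$ lies in a set of measure $O(L^2/N)$. We can therefore select successively $\gg N/L^3$ values of $\eta$ whose events are independent. The probability that none of them occurs is at most $\exp(-n^{\delta-o(1)})$. Since there are only $(N+1)^2$ points $w$, the lemma follows.
\end{proof}

We next modify the chirp $e(s^2/2)$, whose Fourier transform is $e(\frac18-\xi^2/2)$, so that it begins at $s=0$ and its spectrum begins abruptly at $\xi=0$. For $\xi>0$, put
\[
\phi(\xi)=\frac{\xi^2}2+\Big(1-\chi\Big(\frac\xi{3Y}\Big)\Big)\bigg(\lambda\log\xi+\lambda^6\int_0^\xi\log(1+y)\,dy\bigg),
\]
and define
\begin{equation}
b(s)=\int_0^\infty\chi\Big(\frac{Y\xi}{2\lambda}\Big)\,e\big(\tfrac18+s\xi-\phi(\xi)\big)\,d\xi. \label{eqn:b}
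\end{equation}
The integral is summed over a smooth partition of unity into ranges $\xi\asymp H$ with dyadic $H$, and defines a smooth function by~(A). The term $\lambda\log\xi$ will make $b$ negligible for $s\le0$, and the term with $\lambda^6$ will keep $\abs b$ below $1$ on~$[0,Y]$.

\begin{lemma}
\label{lem:end}
We have $b\ll1$, and the following hold.
\begin{enumerate}
\item[(i)] The function $b(s)$ is negligible for $s\le0$, and $b(s)-e(s^2/2)$ is negligible for $s\ge8Y$.
\item[(ii)] On $[Y,8Y]$, we have $b=(1+g)e(\theta)+O(Y^{-2})$, where $\theta$ is real, $\theta''\asymp1$, and $\Var(g)\lesssim1/Y$.
\item[(iii)] There are smooth functions $b_j$ for $0<\abs j\le L$, supported in $[0,Y]$ and satisfying $\abs{b_j(s)}^2\lesssim1/(1+\abs s)$ and $b_j^{(k)}\ll(\lambda^3Y)^k$ for $k\ge0$, such that
\[
\Big\lvert b(s)+\sum_{0<\abs j\le L}b_j(s)z^j\Big\rvert-1
\]
is negligible for all $\abs z=1$ and all $s\in[0,Y]$ outside three intervals of length $O(1/Y)$.
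\end{enumerate}
\end{lemma}

\begin{proof}
For $\xi\le3Y$, we have
\[
\phi'(\xi)=\xi+\lambda^6\log(1+\xi)+\lambda/\xi.
\]
The $k$-th derivative of $\phi(\xi)-\xi^2/2$ is $O(\lambda^7Y^{1-k})$ for $\xi\ge Y/2$ and vanishes for $\xi\ge6Y$. Hence, for $\xi>0$,
\begin{equation}
\xi\phi'\gg\lambda+\xi^2,\qquad\phi^{(k+1)}\ll\phi'\xi^{-k}, \label{eqn:phi1}
\end{equation}
and, for $\xi\ge1$,
\begin{equation}
\phi''\asymp1+\lambda^6/\xi,\qquad\phi^{(k+2)}\ll\phi''\xi^{-k},\qquad\xi\phi''\ll\phi'\ll\xi\phi''\log n. \label{eqn:phi2}
\end{equation}
By (A) and~\eqref{eqn:phi1}, a smoothly cut off part of~\eqref{eqn:b} on which $\abs{s-\phi'}\gg\abs s+\phi'$ is negligible, as are its derivatives in $s$. This covers the whole integral if $s\le0$. Since $\lambda/\xi\le Y/2$ on the support of the integrand, it covers the part $\xi\le7Y$ if $s\ge8Y$. The same part of the Fourier integral for $e(s^2/2)$ is then also negligible by (A), and the two integrands agree for $\xi\ge6Y$. This proves~(i).

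When applying (C), we move the factor $e(-\lambda\log\xi)$ into the amplitude, which then has variation $O(\lambda\log n)$. Put $s_0=10\lambda^6$. For $0\le s\le s_0$, the part $\xi\ge\exp(20)$ is negligible. On the other part the remaining phase has second derivative of size $\gg\lambda^6$, so that
\begin{equation}
b(s)\ll\lambda^{-2}\log n\quad\text{for $0\le s\le s_0$}. \label{eqn:small}
\end{equation}

Now let $s_0\le s\le8Y$, and split the integral using $\chi(\xi)$. The part $\xi\le2$ is $O(\lambda s^{-1}\log n)$ by (C), and is negligible if $s\ge Y$. In the part $\xi\ge1$, there is a unique point $\xi_s$ with $\phi'(\xi_s)=s$, and $\xi_s\ge4$. Outside $[2\xi_s/3,3\xi_s/2]$, we have $\abs{s-\phi'}\gg\xi\phi''$, so that (A) and~\eqref{eqn:phi2} give a negligible contribution. Apply (B) on $[\xi_s/2,2\xi_s]$ and write $\theta(s)=s\xi_s-\phi(\xi_s)$. Using~\eqref{eqn:phi2} to bound the error, we obtain
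\begin{equation}
b(s)=\phi''(\xi_s)^{-1/2}e(\theta(s))+O(\lambda s^{-1}\log n). \label{eqn:stationary}
\end{equation}
For $s\ge Y$, we have $\xi_s\asymp Y$ and the error is $O(Y^{-2})$. Since $\theta''(s)=1/\phi''(\xi_s)$, this proves (ii), and also $b\ll1$.

Write $\sigma=1-\abs b^2$. For $s_0\le s\le2Y$, we have $1-1/\phi''(\xi_s)\asymp\lambda^6/(\xi_s\phi''(\xi_s))$. In this range~\eqref{eqn:phi2} and~\eqref{eqn:stationary} therefore give
\begin{equation}
\lambda^6/s\ll\sigma(s)\ll\lambda^6(\log n)/s,\qquad\sigma(s)>0,\qquad\abs{b(s)}\gg\lambda^{-3}. \label{eqn:slack}
\end{equation}
For $s\le2Y$, the part $\xi\ge6Y$ of~\eqref{eqn:b} is negligible. So, up to errors with negligible derivatives, $b$ and $\sigma$ agree there with functions of size $O(n)$ with spectrum in $[-12Y,12Y]$. Such a function equals its convolution with $Yh(Ys)$ for a fixed Schwartz function $h$. Its $k$-th derivative at $s$ is thus at most $O(Y^k)$ times its maximum modulus on $[s-1,s+1]$, plus a negligible term. Hence
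\begin{equation}
b^{(k)}\ll Y^k\ \text{ on $[0,Y]$},\qquad\sigma^{(k)}\ll\sigma Y^k\log n\ \text{ on $[s_0,Y]$}. \label{eqn:derivatives}
\end{equation}

We now express $b(s)$ as the mean of a unimodular function of $z$ on the unit circle. For $0\le s<s_0$, we use
\[
\frac{b+z}{1+\overline bz}=b+\sum_{j\ge1}\sigma\,(-\overline b)^{j-1}z^j.
\]
For $s_0\le s\le Y$, we use
\[
\frac b{\abs b}\exp\Big(\frac\beta2(z-z^{-1})\Big)=\frac b{\abs b}\sum_{j\in\Z}J_j(\beta)z^j,
\]
where the $J_j$ are Bessel functions and $\beta$ is the solution of $J_0(\beta)=\abs b$ between $0$ and the first positive zero of $J_0$. Let $b_j$ be the coefficient of $z^j$. The terms with $\abs j>L$ have negligible sum, by~\eqref{eqn:small} and $\abs{J_j(\beta)}\le(\beta/2)^{\abs j}/\abs j!$. Parseval's identity gives $\abs{b_j}^2\le\sigma\lesssim1/(1+s)$ for $j\ne0$.

On the closed range in question, $1-J_0(\beta)$ is a smooth function of $\beta^2$ with positive derivative. Hence $\beta$ is $\sqrt\sigma$ times a fixed smooth function of $\abs b\in[0,1]$. By~\eqref{eqn:slack} and~\eqref{eqn:derivatives}, the $k$-th derivatives of $\abs b$, $b/\abs b$, and $\sqrt\sigma$ are $O((\lambda^3Y)^k)$ on $[s_0,Y]$. The same then holds for $b_j$, uniformly in $j$, because $\abs{J_j^{(k)}}\le1$. On $[0,s_0)$, this bound follows from~\eqref{eqn:small} and~\eqref{eqn:derivatives}. Multiplying $b_j$ by $\chi(Ys)\,\chi(Y\abs{s-s_0})\,\chi(Y(Y-s))$ completes the proof of~(iii).
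\end{proof}

Fix a layout as in Lemma~\ref{lem:layout}. Let $E=(t_0,\xi_0)$ be an end of a piece $(c,I,\gamma)$ of rate $\kappa$. Put $\mu=\sqrt{n/\abs\kappa}$, and use the local variable $s=\pm(x-nt_0)/\mu$, with the sign that makes $s$ positive inside $nI$. Then $c(x)=\zeta e(\xi_0x)e(\pm s^2/2)$, where $\abs\zeta=1$ and the sign is that of $\kappa$. For a function $g$, define
\[
g^E(x)=\begin{cases}\zeta e(\xi_0x)\,g(s)&\text{for $\kappa>0$}\\[.5ex]\zeta e(\xi_0x)\,\overline{g(s)}&\text{for $\kappa<0$}.\end{cases}
\]
If $TE$ is the corresponding end of $TP$, then
\begin{equation}
T(g^E)=g^{TE}. \label{eqn:equivariant}
\end{equation}
For a piece with ends $E$ and $E'$, put $p=b^E+b^{E'}-c$. Our main term is
\[
Q=\sum\gamma p,
\]
summed over the pieces of the layout.

By Lemma~\ref{lem:end}~(i), up to negligible errors, $p$ vanishes outside $nI$, equals $b^E$ where $0\le s\le8Y$ (and likewise at $E'$), and equals $c$ in between. By~\eqref{eqn:b}, the function $\hat p$ is smooth and supported in $\Xi$. It equals the Fourier transform of $b^E$ or $b^{E'}$ within $6\lambda^{-6}$ of the endpoints of $\Xi$, and equals $\hat c$ on the rest of~$\Xi$. Since each frequency cell is occupied once, $\abs{F_Q}\le\sqrt n$, with equality at distance at least
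\[
\Delta=4\lambda^7/n
\]
from $N^{-1}\Z$. (For a double piece, the factor $\sqrt2$ in $\abs{\hat c}$ is cancelled by the Fourier coefficients of $\gamma$.) The next lemma closes the remaining gaps.

\begin{lemma}
\label{lem:gaps}
We have $F_{Q^2}\lesssim\sqrt n$. Moreover, there is a Schwartz function $d$, negligible outside $[0,n]$, such that $\hat d$ is supported within $\Delta$ of $N^{-1}\Z$ and
\[
\norm{\hat d}_{L^1}\lesssim n^{-1/2},\qquad\abs{F_{Q+d}(\xi)}=\sqrt n\quad\text{for all $\xi$}.
\]
\end{lemma}

\begin{proof}
Moving the term of $\phi$ that contains $\lambda\log\xi$ into the amplitude, we can write $\hat p=\sqrt n\,g\,e(\Theta)$, where $\Var(g)\lesssim1$ and $\Theta''$ has constant sign and size $\gg n$. By (C), we have $\hat p*\hat p\lesssim\sqrt n$. The first claim follows, because $\gamma^2=1$ on $\Z$ and products of functions $p$ from different pieces are negligible.

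Let $\xi_0\in N^{-1}\Z\cap[0,1)$ and $y=\abs{\xi-\xi_0}\le4\Delta$. On either side of $\xi_0$, we have $F_Q=\sqrt n\,g\,e(-\Theta_0)$. Here $g=\chi(Y\mu y/(2\lambda))$ vanishes for $y\le\Delta/4$ and equals $1$ for $y\ge\Delta$, and
\[
\Theta_0'(\xi)=nt_0\pm\mu\phi'(\mu y),
\]
where $t_0$ is the time of the relevant end and the sign points into its piece. For $y\asymp\Delta$, we have $\mu\phi'(\mu y)\asymp\lambda/\Delta\asymp n\lambda^{-6}$. So in this range $\Theta_0'$ lies in $(0,n)$, and
\[
\min(\Theta_0',n-\Theta_0')\gg\lambda/\Delta,\qquad\Theta_0^{(k+1)}\ll\lambda\Delta^{-k-1}\quad\text{for $k\ge1$}.
\]
Write $\Theta_0'=n/(1+\exp h)$, so that $h^{(k)}\ll\Delta^{-k}\log n$ for $k\ge0$. We join the two sides by putting
\[
\Theta'=\frac n{1+\exp(\chi(2y/\Delta)h)},
\]
which equals $n/2$ for $y\le\Delta/2$. Adding to $\Theta$ a smooth step of height at most~$1$ in the range $y\le\Delta/2$, we can arrange that $e(\Theta)=e(\Theta_0)$ for $y\ge\Delta$ on both sides. Then $G=\min(\Theta',n-\Theta')$ is positive and satisfies
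\[
G\gg\lambda/\Delta,\qquad\Theta^{(k+1)}\ll G\,(\Delta/\log n)^{-k}\quad\text{for $k\ge1$}.
\]

Define $\hat d=\sqrt n\,e(-\Theta)-F_Q$ near each $\xi_0$, and $\hat d=0$ elsewhere. This vanishes for $y\ge\Delta$, so $\norm{\hat d}_{L^1}\ll N\Delta\sqrt n$. Finally, multiply both terms of $\hat d$ by $1-\chi(y/\Delta)$ and apply (A) to each, with $H=\Delta/\log n$. For $x\notin[0,n]$, the derivatives $x-\Theta'$ and $x-\Theta_0'$ of the phases have size $\gg\lambda/\Delta+\operatorname{dist}(x,[0,n])$. Hence $d(x)$ is negligible there.
\end{proof}

The correction to $Q$ will carry a random phase. Fix a smooth real function $\varphi$, supported in $[-1,2]$ and equal to $1$ on $[0,1]$. Let
\[
\Phi(x)=\sum_{l\in\Z}\vartheta_l\,\varphi(x/\lambda^4-l),
\]
where the $\vartheta_l$ are independent and uniform on $[0,1]$. Then $\Phi^{(k)}\ll\lambda^{-4k}$. Each $\Phi(x)$ is uniform modulo $1$ and is independent of the values of $\Phi$ at distance more than $3\lambda^4$ from $x$.

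\begin{lemma}
\label{lem:moment}
Let $m\in\{1,2\}$, let $j_1,\dots,j_m$ be nonzero integers, and let $B\in L^2(\R)$ be nonnegative with compact support. Let $K$ be a nonrandom function with $\abs{K(y_1,\dots,y_m)}\le B(y_1)\cdots B(y_m)$. Then, except with negligible probability,
\[
\bigg\lvert\int_{\R^m}K(y_1,\dots,y_m)\prod_{i=1}^me(j_i\Phi(y_i))\,dy\bigg\rvert\le\lambda^5\norm B_{L^2}^m.
\]
\end{lemma}

\begin{proof}
Let $B_l$ be the integral of $B$ over $[l\lambda^4,(l+1)\lambda^4]$, so that $\sum B_l^2\le\lambda^4\norm B_{L^2}^2$. Expand the $2A$-th moment of the left hand side as an integral over $2Am$ variables. The expectation vanishes if one variable is at distance more than $3\lambda^4$ from all others. Otherwise the variables split into clusters of diameter $O(\lambda^4)$, each with $k\ge2$ members. By H\"older's inequality, such a cluster contributes a factor $\ll\sum B_l^k\le(\sum B_l^2)^{k/2}$. The moment is therefore $O((\lambda^2\norm B_{L^2})^{2Am})$, and Markov's inequality bounds the exceptional probability by $O(\lambda^{-2A})$.
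\end{proof}

We now prove~\eqref{eqn:goal}. For each pair $(P,TP)$ of the layout and each end $E$ of $P$, take $\eta$ from Lemma~\ref{lem:layout}, applied with $w=E$ if $P$ is single and with $w=E-(0,\frac14)$ if $P$ is double. Consider
\begin{equation}
\gamma(x)\sum_{0<\abs j\le L}b_j^E(x)\,e\big(j\eta x+j\Phi(x)\big). \label{eqn:filler}
\end{equation}
Expanding $\gamma$ into exponentials, we write this as a sum of at most $4L$ functions~$u_0$. Each is supported within $O(n\lambda^{-6})$ of $nt_0$, where $t_0$ is the time of~$E$. After removal of its linear phase, its $k$-th derivative is $O(\lambda^{-3k})$ by Lemma~\ref{lem:end}~(iii). So $u_0$ is localised at one of the points~\eqref{eqn:starts}. Take a route $P_1,\dots,P_7$ from this point and put $u_i=M_iu_0$. Then $u_7=Tu_0$. Define
\[
V=\sum(u_0+u_1+\dots+u_7),
\]
summed over all $O(NL)$ functions $u_0$. We group the terms of $V$ in two ways.

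First let $i$ be odd. The Fourier transform of $u_{i-1}+u_i$ is negligible except in the frequency cell of the single piece $P_i$, at distance at least $\lambda^{-2}/2$ from its endpoints. There we have $F_{Q+d}=\hat c_i$. By~\eqref{eqn:perp}, the real part of $\overline{F_{Q+d}}\,F_V$ is thus negligible on $\R/\Z$, and so
\begin{equation}
\abs{F_{Q+d+V}}^2=n+\abs{F_V}^2+O(1). \label{eqn:pythagoras}
\end{equation}

Now let $i\in\{2,4,6\}$. Then $u_{i-1}+u_i$ is negligible except at times in the interval of $P_i$ at distance at least $\lambda^{-2}/2$ from its endpoints. In particular, $V$ is negligible outside $[0,n]$. For a piece $P=(c,I,\gamma)$, let $U$ be the sum of all $u_{i-1}$ with $i$ even and $P_i=P$. By~\eqref{eqn:perp}, the corresponding pairs contribute to $V$, at integers,
\begin{equation}
ic\psi,\quad\text{where}\quad\psi=2\im(\overline cU). \label{eqn:psi}
\end{equation}
The remaining terms $u_0$ and $u_7$ add up to the functions~\eqref{eqn:filler} and their images under $T$.

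We claim that $\Phi$ can be chosen such that, for all routes, all pieces, and all~$\xi$,
\begin{gather}
F_V(\xi)\lesssim n^{1/4},\qquad u_i(k)\lesssim n^{-1/4}\quad\text{for $1\le i\le6$ and $k=0,\dots,n$}, \label{eqn:first}\\
\sum_{k\in nI}\gamma(k)c(k)\psi(k)^2e(-k\xi)\lesssim1, \label{eqn:second}\\
F_{QV}(\xi)\lesssim\sqrt n. \label{eqn:mixed}
\end{gather}
Up to negligible errors, these functions of $\xi$ are trigonometric polynomials of degree at most $n$ with coefficients $O(n^2)$. It therefore suffices to consider $n^5$ equally spaced values of $\xi$ and to show that each single estimate fails with negligible probability.

Each $u_0$ is a nonrandom function times $e(j\Phi)$ with $j\ne0$. By Lemma~\ref{lem:end}~(iii), the function $B=\sum\abs{u_0}$ satisfies $\norm B_{L^2}^2\lesssim\sqrt n$. Hence~\eqref{eqn:first} follows from Lemmas~\ref{lem:seven}~(ii) and~\ref{lem:moment}.

For~\eqref{eqn:second}, note that $\kappa_2,\kappa_4,\kappa_6$ are distinct, so all terms of $U$ have the same index $i-1$. We have
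\[
c\psi^2=-\overline cU^2+2c\abs U^2-c^3\overline U^2.
\]
Insert the kernels from Lemma~\ref{lem:seven}~(ii) and sum over $k$ first. The three terms lead to chirps of rates $2\rho_{i-1}-\kappa_i$, $\kappa_i$, and $3\kappa_i-2\rho_{i-1}$. For $i=2,4,6$, these are
\[
(-2,\,1,\,4),\qquad(\tfrac34,\,\tfrac12,\,\tfrac14),\qquad(-\tfrac52,\,-\tfrac12,\,\tfrac32).
\]
None is zero. By (C), the sum in~\eqref{eqn:second} is thus a sum of $O(N^2L^2)$ double integrals as in Lemma~\ref{lem:moment}, with kernels of size $O(n^{-1/2}B(y_1)B(y_2))$. This gives~\eqref{eqn:second}.

For~\eqref{eqn:mixed}, we have $F_{Qu_i}(\xi)=\int\hat u_i(y)F_Q(\xi-y)\,dy$. Since $u_i$ is localised, we can restrict the integral to a nonrandom interval of length $1$, with negligible error. It then equals the inner product of $u_i$ with a nonrandom function $h$ satisfying $\norm h_{L^2}\le\sqrt n$. This has the same modulus as the inner product of $u_0$ with $M_i^{-1}h$. Since $u_0\ll1$, Lemma~\ref{lem:moment} applied with $\abs{u_0\,M_i^{-1}h}$ in place of $B$ gives~\eqref{eqn:mixed}. The claim is proved, and we fix such a $\Phi$.

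We next find unimodular numbers $a(0),\dots,a(n)$ such that $r=a-Q-V$, extended by zero outside $\{0,\dots,n\}$, satisfies
\begin{equation}
r\lesssim1,\qquad\sum_k\abs{r(k)}\lesssim\sqrt n,\qquad F_r\lesssim1. \label{eqn:remainder}
\end{equation}
We treat each of the at most $N$ pieces separately and suppress negligible errors. There are three ranges.
\begin{itemize}
\item Suppose that $0\le s\le Y$ at an end $E$. If the piece is the first of its pair, then $Q+V$ is the sum of $\gamma b^E$ and~\eqref{eqn:filler}. By Lemma~\ref{lem:end}~(iii), this is unimodular at all but $O(\lambda^6)$ integers of the range. If the piece is the second of its pair, then $Q+V$ is the image of such a sum under $T$, by~\eqref{eqn:equivariant} and $u_7=Tu_0$, and the same conclusion holds. We take $a=1$ at the exceptional integers and $a=(Q+V)/\abs{Q+V}$ at the others.
\item Suppose that $Y<s\le8Y$ at an end $E$. Then $Q+V=\gamma b^E$, and we take $a=\gamma\,e(\theta)^E$, with $\theta$ as in Lemma~\ref{lem:end}~(ii). Here $r\lesssim1/Y$, and by (C) the contribution to $F_r$ is $\lesssim\sqrt n/Y+n/Y^2\lesssim1$.
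\item On the rest of $nI$, we have $Q+V=c(\gamma+i\psi)$ by~\eqref{eqn:psi}, and $\psi\lesssim n^{-1/4}$ by~\eqref{eqn:first}. We may assume that $\delta$ is so small that $\abs\psi\le\frac12$. We take $a=c(\gamma\sqrt{1-\psi^2}+i\psi)$. Then $r=-\frac12\gamma c\psi^2+O(\psi^4)$, and~\eqref{eqn:second} applies.
\end{itemize}
This establishes~\eqref{eqn:remainder}.

It remains to include $d$. Extend $a$ by zero. By~\eqref{eqn:first} and Lemma~\ref{lem:end}~(iii), we have $V\lesssim1$ on $\Z$ and $\sum_k\abs{V(k)}^2\lesssim\sqrt n$. With~\eqref{eqn:remainder}, this shows that $a^2-Q^2-2QV$ has $\ell^1$ norm $\lesssim\sqrt n$. Lemma~\ref{lem:gaps} and~\eqref{eqn:mixed} then give $F_{a^2}\lesssim\sqrt n$, and therefore
\begin{equation}
F_{a^2\overline d}(\xi)=\int\overline{\hat d(y)}\,F_{a^2}(\xi+y)\,dy\lesssim1. \label{eqn:last}
\end{equation}
Put $a'=a\exp(2i\im(\overline ad))$. On $\{0,\dots,n\}$, this sequence is unimodular and
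\[
a'=a+d-a^2\overline d+O(\abs d^2),
\]
where $\abs d\le\norm{\hat d}_{L^1}\lesssim n^{-1/2}$. Recall that $Q$, $V$, and $d$ are negligible outside $[0,n]$. From~\eqref{eqn:remainder} and~\eqref{eqn:last} we obtain
\[
F_{a'}-F_{Q+d+V}\lesssim1.
\]
By~\eqref{eqn:pythagoras} and~\eqref{eqn:first}, we also have $\abs{F_{Q+d+V}}-\sqrt n\lesssim1$. This proves~\eqref{eqn:goal}, and hence the theorem.

\section{Proof of Theorem~\ref{thm:roots}}

We may assume that $\epsilon<1$. By Theorem~\ref{thm:flat}, there is a polynomial $f(z)=\sum_{k=0}^{n-1}a_kz^k$ with unimodular coefficients and $D(f)\le n^{\epsilon/3}$. Replace each $a_k$, independently, by one of the two neighbouring $q$-th roots of unity $a_ke^{i\theta_k}$, where $\abs{\theta_k}\le2\pi/q$ and the probabilities are chosen so that $\theta_k$ has mean zero. Since $q\ge\sqrt n$, the resulting polynomial satisfies
\[
f_n(z)=f(z)+i\sum_{k=0}^{n-1}\theta_ka_kz^k+O(1)\quad\text{for $\abs z=1$}.
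\]
By Hoeffding's inequality, with positive probability the sum is $O(\sqrt{\log n})$ at all $n^2$-th roots of unity. Its derivative is $O(n^{3/2})$, so the same bound then holds on the whole circle. Thus we can arrange that $D(f_n)\le2n^{\epsilon/3}$.

Write $\abs{f_n}^2=n(1+h)$ on the circle. Then $h$ has mean zero and $h\ll n^{-1/2+\epsilon/3}$. Hence
\[
\norm{f_n}_4^4-\norm{f_n}_2^4=n^2\norm h_2^2\ll n^{1+2\epsilon/3}.
\]
Since $\log(1+h)\ge h-h^2$ for $\abs h\le\frac12$, we also have
\[
M(f_n)\ge\sqrt n\,\exp\big(-\tfrac12\norm h_2^2\big)\ge\sqrt n-O(n^{-1/2+2\epsilon/3}).
\]
The three assertions follow for all sufficiently large $n$.

\end{document}
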